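# Anosov geodesic flows on embedded surfaces of every genus at least two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $g\ge2$ there is a closed real-analytic surface of genus $g$ embedded in $\mathbb R^3$ whose geodesic flow is Anosov. This range of genera is optimal. The smallest genus previously known to occur was $17{,}288{,}843{,}803$. More generally, every embedded closed polyhedral surface whose angle sums all exceed $2\pi$ can be approximated by embedded Anosov surfaces. The proof uses no computer calculation.

## 1. Introduction

Call a closed surface in $\mathbb R^3$ *Anosov* if the geodesic flow of its induced metric is Anosov. Every closed surface in $\mathbb R^3$ has points of positive curvature, so it is not obvious that such surfaces exist. The known results are as follows.

- Donnay and Pugh [DP1, DP2], answering a question of Herman, constructed examples of large, unspecified genus. Another proof is in [DV1].
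- Donnay and Visscher [DV2] gave a computer-assisted example of genus $17{,}288{,}843{,}803$. To our knowledge this is the best previous upper bound for the minimal genus.
- In the ambient space $S^3$, Kourganoff [Ko] obtained every genus $g\ge11$.
- Genus $0$ and genus $1$ are impossible, by theorems of Klingenberg [Kl] and E. Hopf [Ho].

We determine exactly which genera occur in $\mathbb R^3$.

**Theorem A.** *For every $g\ge2$ there is a closed, connected, real-analytic embedded surface of genus $g$ in $\mathbb R^3$ with Anosov geodesic flow. In particular, the minimal genus of an embedded Anosov surface is $2$. These surfaces can be chosen to have focal points.*

The last sentence supplies embedded Anosov examples with focal points, whose existence is asked about in [DV2]. Theorem A follows from a general smoothing theorem.

**Theorem B.** *Let $\Pi\subset\mathbb R^3$ be a closed connected embedded polyhedral surface whose angle sum at every vertex exceeds $2\pi$, and let $\delta>0$. Then there are a real-analytic embedded Anosov surface $\Sigma$, with focal points, and a homeomorphism $\Pi\to\Sigma$ moving each point by less than $\delta$.*

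Unlike [DV2], we do not give numerical values for the small parameters of the construction. The genus does not depend on them.

**Method.** The earlier constructions join two nearly flat sheets by many tubes. We instead place all the positive curvature near the vertices of a polyhedron and spread it over many length scales, which adds no topology.

Near a vertex, our surface meets the sphere of radius $r$ in a curve $r\gamma^{\varepsilon\log r}$, where $\gamma^s$ is an isotopy of curves in the unit sphere. Its Gauss curvature is approximately $-\varepsilon\mu/r^2$, where $\mu$ is the rate at which the normal motion of $\gamma^s$ creates length. A geodesic on a cone that misses the apex sweeps out an angle of exactly $\pi$. So we only need $\mu$ to have positive integral over each arc of length $\pi$.

Sections 2–4 construct isotopies with this property, using oscillations in the spirit of Nash's corrugations [N]. Sections 5–6 prove Theorem B. Section 7 provides the polyhedra.

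**Results used.** Besides the $C^1$-openness of Anosov vector fields, we use three published theorems.

- **Eberlein** [E, Theorem 3.2]. A closed surface without conjugate points has Anosov geodesic flow if and only if, along every unit speed geodesic, the only solution of $J''+KJ=0$ bounded on $\mathbb R$ is zero.
- **Gage–Grayson** [Ga, Gr], as stated in [BLZ, Theorem 1.1]. Under curve shortening flow, a smooth simple closed curve in $S^2$ remains simple. Either it converges smoothly to a great circle as time tends to infinity, or it shrinks to a point in finite time and, after rescaling, converges smoothly to a round circle.
- **Angenent** [An]. A nonzero solution of a scalar linear second order parabolic equation on the circle, with smooth coefficients, has finitely many zeros at each positive time.

## 2. Expanding isotopies

A *curve* is a smooth embedded circle in the unit sphere $S^2$. We allow all reparametrizations, including those reversing orientation. An *isotopy* is a smooth family $c^s=c(s,\cdot)$ of curves, with $s$ in a compact interval. Variables used as subscripts denote partial derivatives.

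Let $\sigma$ be arclength, $T=c_\sigma$ and $N=c\times T$. The geodesic curvature $k$ is given by $T_\sigma=kN-c$ and $N_\sigma=-kT$. Put
$$v=c_s\cdot N,\qquad \mu=-kv .$$
The function $\mu$ does not depend on how the curves are parametrized. For any parameter $\theta$, differentiating $c_s\cdot T$ gives
$$\int_{\theta_1}^{\theta_2}\mu\,d\sigma=\int_{\theta_1}^{\theta_2}c_{s\theta}\cdot T\,d\theta-\big[c_s\cdot T\big]_{\theta_1}^{\theta_2}.\tag{1}$$
Note that $c_{s\theta}\cdot T=\partial_s|c_\theta|$. If $c=P/|P|$, then $k$ and $v$ are positive multiples, respectively, of
$$\det(P,P_\theta,P_{\theta\theta})\quad\text{and}\quad\det(P,P_\theta,P_s).\tag{2}$$
For a small function $y$ on a curve $\alpha$, write $\alpha[y]=(\cos y)\,\alpha+(\sin y)\,N$ for its normal graph.

**Definition.** An isotopy is *expanding* if $\int\mu\,d\sigma>0$ on every arc of length $\pi$ of every $c^s$. Write $\alpha\prec\beta$ if there is an expanding isotopy from $\alpha$ to $\beta$. A curve is *bent* if it contains no geodesic arc of length $\pi$.

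By compactness, being bent is a $C^2$-open condition.

**Lemma 1.**

(a) *Two consecutive expanding isotopies can be joined into one, changing them only near the junction. In particular, $\prec$ is transitive.*

(b) *If $\alpha\prec\beta$, then $\alpha'\prec\beta'$ whenever $\alpha',\beta'$ are sufficiently $C^1$-close to $\alpha,\beta$.*

(c) *If $\alpha$ is bent, then $\alpha[\tau k]\prec\alpha\prec\alpha[-\tau k]$ for all small $\tau>0$.*

*Proof.* (a) Near the junction $s=0$, write the two isotopies as normal graphs $y_-(s)$ and $y_+(s)$ over their common curve. Let $p$ be the convolution of $\min(s,0)$ with a narrow even nonnegative mollifier, and use the graph of
$$y_-(p(s))+y_+(s-p(s)).$$
The modified curves are smoothly close to the common curve. Since $0\le p'\le1$, their normal velocities are uniformly close to convex combinations of the two velocities at the junction. The expanding condition is open, and it is convex in $v$.

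(b) Let $c$ be an expanding isotopy from $\alpha$ to $\beta$, with $0\le s\le1$. Project $c+(1-s)(\alpha'-\alpha)+s(\beta'-\beta)$ radially to $S^2$. This changes $c,c_s,c_\theta,c_{s\theta}$ by uniformly small amounts. The result is therefore an isotopy, and by (1) and compactness it is expanding.

(c) The isotopy $s\mapsto\alpha[-sk]$ has $\mu=k^2$ at $s=0$. ∎

For $b>0$, let $S(b)$ be the radial projection of $(\cos\theta,\sin\theta,b\sin2\theta)$. For the isotopy $b\mapsto S(b)$, the determinants (2) are $-3b\sin2\theta$ and $\sin2\theta$. So this isotopy is expanding. Define
$$\mathcal R=\{\gamma: S(b)\prec\gamma\text{ for some }b>0\},$$
and let $\overline{\mathcal R}$ be its $C^1$-closure in the set of curves. The set $\mathcal R$ is $C^1$-open and contains every $S(b)$. By Lemma 1,
$$\alpha\in\overline{\mathcal R},\ \ \alpha\prec\beta\quad\Longrightarrow\quad\beta\in\mathcal R.\tag{3}$$

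**Theorem C.** *Every bent curve of length greater than $2\pi$ belongs to $\mathcal R$.*

## 3. Redistributing the growth of length

The next proposition is the main step. For curves of length just above $2\pi$, it converts growth of the total length into growth on every arc of length $\pi$.

**Proposition 2.** *Let $c$ be an isotopy of bent curves of lengths $L(s)>2\pi$, and let $M(s)=\max|\mu(s,\cdot)|$. Suppose that*
$$L'>2M\,(L-2\pi)\quad\text{for all }s.$$
*If the initial curve belongs to $\mathcal R$, so does the final curve.*

*Proof.* **Step 1: reductions.** Parametrize by arclength, so that $c(s,\sigma+L)=c(s,\sigma)$, and put $w=c_s\cdot T$. We often suppress $s$. By (1),
$$w_\sigma=-\mu,\qquad w(\sigma+L)=w(\sigma)-L'.$$
Put $d=L/2-\pi>0$ and choose a constant $\kappa>0$ such that
$$L'/2-2Md>8\kappa\quad\text{for all }s.\tag{4}$$
The function
$$D(\sigma)=w(\sigma+L/2)-w(\sigma)+L'/2$$
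is $2M$-Lipschitz and satisfies $D(\sigma+L/2)=-D(\sigma)$. In particular, it has a zero for each $s$.

It suffices to prove the proposition on each interval of a finite subdivision. By uniform continuity, after shifting $\sigma$ by a constant on each interval, we may therefore assume
$$|D(s,0)|<\kappa\quad\text{for all }s\in[s_0,s_1].\tag{5}$$

Now replace $c^s$ by $c^s[\tau(s-s_0)k]$, with $\tau>0$ small, and parametrize by arclength again. This preserves (4), (5), the inequality $L>2\pi$, and the initial curve. By Lemma 1(c) and (3), it is enough to show that the new final curve lies in $\overline{\mathcal R}$.

Since $\mathcal R$ is open, it is therefore enough to construct expanding isotopies $\Gamma$, depending on an integer $n$, with $\Gamma^s\to c^s$ in $C^1$ as $n\to\infty$.

**Step 2: the perturbation.** Write $x^+=\max(x,0)$. Choose a smooth function $q$ that vanishes on $(-\infty,\kappa]$ and satisfies $|q(x)^2/2-x^+|\le2\kappa$. Put
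$$a=q(D),\qquad b=q(-D).$$
These functions have disjoint supports. By (5), they vanish near the *cuts* $\sigma\in(L/2)\mathbb Z$.

Let $\lambda(s)=\pi n^3/d(s)$, and choose $\psi(s)$ with $\psi'=n^4\lambda$. Define $\Phi=\lambda\sigma+\psi$ for $0\le\sigma<L/2$, and extend it with period $L/2$. Set
$$y=\frac{a}{n^2\lambda}\sin\Phi+\frac{\sqrt2\,b}{n^9}\sin\Phi\,\sin(n^7\sigma)\qquad(0\le\sigma\le L).$$
Extend $y$ with period $L$, and put $\Gamma^s=c^s[y]$. The function $y$ is smooth, because it vanishes near the cuts.

The first term of $y$ is a travelling wave, which transports length along the curve. The second reproduces the oscillating effect of that wave on the opposite part of the curve, without the transport.

In the following estimates $0\le\sigma\le L$, and the constants are independent of $n,s,\sigma$. Away from the cuts, $\Phi_\sigma=\lambda$ and $\Phi_s=n^4\lambda+O(n^3)$. On the support of $a$,
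$$\begin{aligned}
y_\sigma&=n^{-2}\big(a\cos\Phi+\lambda^{-1}a_\sigma\sin\Phi\big),\\
y_s&=n^2a\cos\Phi+O(n^{-2}),\\
y_{\sigma s}&=n^2\big(-\lambda a\sin\Phi+a_\sigma\cos\Phi\big)+O(n).
\end{aligned}$$
On the support of $b$,
$$\begin{aligned}
y_\sigma&=\sqrt2\,n^{-2}b\sin\Phi\cos(n^7\sigma)+O(n^{-6}),\\
y_s&=O(n^{-2}),\\
y_{\sigma s}&=\sqrt2\,n^2\lambda b\cos\Phi\cos(n^7\sigma)+O(n).
\end{aligned}$$
In particular $y=O(n^{-5})$ and $y_\sigma=O(n^{-2})$. So $\Gamma$ is an isotopy for large $n$, and $\Gamma^s\to c^s$ in $C^1$. Multiplying the expressions above gives
$$y_\sigma y_s=a^2\cos^2\Phi+O(n^{-1}),\tag{6}$$
$$y_\sigma y_{\sigma s}=\tfrac\lambda2(b^2-a^2)\sin2\Phi+aa_\sigma\cos2\Phi+\tfrac\lambda2b^2\sin2\Phi\cos(2n^7\sigma)+O(n^{-1}).\tag{7}$$

**Step 3: the effect on $\mu$.** Let $\ell=|\Gamma_\sigma|$ and
$$\tilde w(\sigma)=\frac{\Gamma_s\cdot\Gamma_\sigma}{\ell}-\int_0^\sigma\ell_s\,d\sigma .$$
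By (1), we must show that $\tilde w(\sigma)>\tilde w(\sigma')$ whenever $[\sigma,\sigma']$ parametrizes an arc of $\Gamma^s$ of length $\pi$.

With $\tilde N=-(\sin y)c+(\cos y)N$, we have
$$\begin{aligned}
\Gamma_\sigma&=(\cos y-k\sin y)\,T+y_\sigma\tilde N,\\
\Gamma_s&=\big(w\cos y+(N_s\cdot T)\sin y\big)\,T+(v+y_s)\tilde N .
\end{aligned}$$
Hence $\ell=1+O(n^{-4})$. Since $y_s=O(n^2)$ and $y_\sigma y_{\sigma s}=O(n^3)$, it follows that
$$\frac{\Gamma_s\cdot\Gamma_\sigma}{\ell}=w+y_\sigma y_s+O(n^{-2}),\qquad \ell_s=-ky_s+y_\sigma y_{\sigma s}+O(n^{-1}).$$

We integrate each oscillating term of $\ell_s$ by parts once. The cuts contribute nothing, since $a$ and $b$ vanish near them.

- The integral of $ky_s$ is $O(n^2/\lambda)=O(n^{-1})$.
- The first term of (7) integrates to $\frac14(a^2-b^2)\cos2\Phi+O(\lambda^{-1})$.
- The second integrates to $O(\lambda^{-1})$.
- The third integrates to $O(\lambda^2/n^7)=O(n^{-1})$.

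Together with (6), this gives
$$\tilde w=W+O(n^{-1}),\qquad W=w+\tfrac12a^2+\tfrac14(a^2+b^2)\cos2\Phi.\tag{8}$$
Both $\tilde w$ and $W$ change by an amount independent of $\sigma$ under $\sigma\mapsto\sigma+L$. So (8) extends from $[0,L]$ to $[0,2L]$.

**Step 4: positivity.** An arc of length $\pi$ starting at $\sigma\in[0,L]$ ends at $\sigma'=\sigma+\pi+O(n^{-4})$. Since $W_\sigma=O(n^3)$,
$$\tilde w(\sigma)-\tilde w(\sigma')=W(\sigma)-W(\sigma+\pi)+O(n^{-1}).$$
By the choice of $q$, we have $|W-U-V|\le3\kappa$, where
$$U=w+D^+=\max\{w(\sigma),\,w(\sigma+L/2)+L'/2\},\qquad V=\tfrac12|D|\cos2\Phi .$$

The function $U$ is $M$-Lipschitz, and $U(\sigma+L/2)=U(\sigma)-L'/2$. As $\pi=L/2-d$, we get
$$U(\sigma)-U(\sigma+\pi)\ge L'/2-Md.$$

The function $V$ has period $L/2$, so $V(\sigma+\pi)=V(\sigma-d)$. If $[\sigma-d,\sigma]$ contains no cut, then $\cos2\Phi$ has the same value at both endpoints, because $\lambda d=\pi n^3$. In that case $|V(\sigma)-V(\sigma-d)|\le Md$. If it contains a cut, then (5) and the Lipschitz bound for $D$ give $|V(\sigma)|+|V(\sigma-d)|\le\kappa+Md$.

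Altogether,
$$\tilde w(\sigma)-\tilde w(\sigma')\ge L'/2-2Md-7\kappa-O(n^{-1}).$$
By (4), this is positive for large $n$. ∎

**Corollary 3.** *Let $c^{s,x}$, for $0\le s\le s_1$ and $0\le x\le x_1$, be a $C^1$-continuous family of curves of length $2\pi+x$. Suppose that, on $x>0$:*

- *the family is smooth and its curves are bent;*
- *$k$ and $c_s$ are bounded, and $x\,c_x\to0$ uniformly as $x\to0$;*
- *$c^{0,x}\in\mathcal R$.*

*Then $c^{s_1,0}\in\overline{\mathcal R}$.*

*Proof.* Fix $C>2(1+\sup|k|\,|c_s|)$ and follow the path $x=\delta e^{Cs}$. Its velocity is $c_s+Cx\,c_x$, so $2M<C$ for small $\delta$. Also $L'=C(L-2\pi)$. By Proposition 2, its final curve lies in $\mathcal R$. Let $\delta\to0$. ∎

## 4. Proof of Theorem C

Let $\mathcal E$ be the set of curves of length exactly $2\pi$ that are not great circles. These curves are bent. Indeed, if one half of such a curve were geodesic, the other half would join antipodal points with length $\pi$. It would then be geodesic too, and the smooth curve would be a great circle.

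**Step 1: $\mathcal E$ meets $\overline{\mathcal R}$.** Consider the radial projection of $(\cos\theta,\sin\theta,z)$ with $z=s+b\sin2\theta$. Its length is
$$\int_0^{2\pi}\frac{\sqrt{1+z^2+z_\theta^2}}{1+z^2}\,d\theta=2\pi+\pi\big(\tfrac32b^2-s^2\big)+O\big((s^2+b^2)^2\big).$$
This is even in each of $s$ and $b$, so it is an analytic function of $(s^2,b^2)$ near $0$. By the implicit function theorem, the length equals $2\pi+x$ when $b^2=B(s^2,x)$. Here $B$ is analytic, $B(0,0)=0$, and both partial derivatives of $B$ are positive at $0$.

For small $s,x\ge0$, the function $b=\sqrt{B(s^2,x)}$ is thus comparable to $s+\sqrt x$. Hence $b_s=O(1)$ and $xb_x=O(\sqrt x)$. By (2), $k$ has the sign of $s-3b\sin2\theta$, so the curves are bent when $b>0$. At $s=0$ they are the curves $S(b)$. Corollary 3, with a small $s_1>0$, gives a curve in $\mathcal E\cap\overline{\mathcal R}$.

**Step 2: isotopies within $\mathcal E$ preserve membership in $\overline{\mathcal R}$.** Let $c^s\in\mathcal E$ be an isotopy with $c^0\in\overline{\mathcal R}$. The length of $c^s[-bk]$ has $b$-derivative $\int k^2d\sigma>0$ at $b=0$. It therefore equals $2\pi+x$ for a smooth function $b(s,x)$ with $b(s,0)=0$ and $b_x>0$. For $s=0$ and small $x>0$, these curves lie in $\mathcal R$ by Lemma 1(c) and (3). Apply Corollary 3.

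**Step 3: any two curves of $\mathcal E$ are isotopic within $\mathcal E$.** Under curve shortening flow, the length of a curve of $\mathcal E$ immediately drops below $2\pi$. By Gage–Grayson, it shrinks to a round point. Shortly before it does so, it can be deformed through short curves to a small round circle. Any two small round circles are joined through small round circles. So two given curves of $\mathcal E$ are joined by an isotopy $c^s$ of curves of length at most $2\pi$, none of which is a great circle.

We now restore the length. Use a parameter $\theta\in\mathbb R/2\pi\mathbb Z$, and put $\ell=|c_\theta|$ and $y=(\sin m\theta-k)/m$, with $m$ a large integer. For $0\le b\le2$, the normal graphs $c^s[by]$ are embedded and have length
$$\mathcal L(s,b)=\int_0^{2\pi}\sqrt{\ell^2(\cos by-k\sin by)^2+b^2y_\theta^2}\;d\theta .$$
The integrand and its first two $b$-derivatives differ by $O(1/m)$ from those of $\sqrt{\ell^2+b^2\cos^2m\theta}$. So for large $m$ we have $\mathcal L_{bb}>0$ and $\mathcal L(s,2)\ge8-O(1/m)>2\pi$. Moreover,
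$$m\,\mathcal L_b(s,0)=\int k^2\ell\,d\theta-\int k\ell\sin m\theta\,d\theta>0$$
for large $m$, uniformly in $s$.

Thus $\mathcal L_b>0$ everywhere, and $\mathcal L(s,b)=2\pi$ has a unique solution $b(s)\in[0,2)$. This solution is smooth and vanishes at both ends of the isotopy. The resulting curves are not great circles, since their first variation of length $\mathcal L_b$ is nonzero.

Steps 1–3 show that $\mathcal E\subset\overline{\mathcal R}$.

**Step 4: longer curves.** Let $\gamma$ be bent and of length greater than $2\pi$. By Lemma 1(b) and (c), there is a nearby bent curve $\gamma'\prec\gamma$, of length greater than $2\pi$, that does not bisect the area of $S^2$.

Run curve shortening flow from $\gamma'$. By Gauss–Bonnet, the enclosed area satisfies $A'=A-2\pi$. So the flow neither passes through nor converges to a great circle. It therefore shrinks to a round point, and at some positive time it passes through a curve $\gamma''\in\mathcal E$.

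Along the flow $k_t=k_{\sigma\sigma}+(k^2+1)k$. By Angenent's theorem, all its curves are bent. The reversed flow has $\mu=k^2$, so it is expanding. Hence $\gamma''\prec\gamma'\prec\gamma$, and (3) gives $\gamma\in\mathcal R$. ∎

## 5. Smoothing a polyhedron

Let $\Pi$ be as in Theorem B, triangulated without adding vertices. After a small perturbation of the vertices, no two adjacent triangles are coplanar. The *link* of a vertex is the simple spherical polygon of directions of $\Pi$ at that vertex. Its sides are shorter than $\pi$, and its length exceeds $2\pi$.

### 5.1. Rounding the edges

Fix a smooth even function $F$ with $F(t)=|t|$ for $|t|\ge1$ and $F''>0$ on $(-1,1)$. Since $(F-tF')'=-tF''$, we also have $F-tF'>0$ on $(-1,1)$.

For an edge of length $l$, choose Euclidean coordinates in which the edge is $[0,l]\times\{(0,0)\}$ and its two faces lie in $z=m|y|$, with $m>0$. Given a smooth positive function $\eta$ on $(0,l)$, replace the strip $|y|<\eta(x)$ in these faces by the graph
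$$z=m\,\eta(x)F(t),\qquad t=y/\eta(x).$$
There is $u_0>0$ such that, wherever $\eta\le u_0\min(x,l-x)$, these new strips meet neither each other nor the other faces. Direct differentiation gives
$$z_{xx}z_{yy}-z_{xy}^2=m^2\,\frac{\eta''}{\eta}\,F''(t)\big(F(t)-tF'(t)\big).\tag{9}$$
So the open strip has Gauss curvature $K<0$ if $\eta''<0$.

Take $\eta=ux$ on all edges at a given vertex, where $0<u\le u_0$. This produces the cone over a smooth curve $\Lambda(u)$, which is the link with its corners rounded. Decrease $u_0$ so that $\Lambda(u_0)$ has length greater than $2\pi$ at every vertex.

A rounded corner is the projection of $P=(1,ut,muF(t))$ for $|t|<1$, and
$$\det(P,P_t,P_{tt})=mu^2F''>0,\qquad \det(P,P_t,P_u)=mu(F-tF')>0.$$
Every arc of length $\pi$ meets a rounded corner, and $k=0$ elsewhere. So $\Lambda(u)$ is bent, and *decreasing* $u$ gives an expanding isotopy.

Put $u_1=e^{-5}u_0$. On each edge, choose a smooth concave function $h(x)\le\min(x,l-x)$ that equals $\min(x,l-x)$ near the endpoints and has $h''<0$ where $h'=0$. For small $\varepsilon>0$, use
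$$\eta=u_1h^{1-\varepsilon}.$$
Then $\eta''<0$, and $\eta\le u_0h$ wherever $h\ge e^{-5/\varepsilon}$.

The *outer model* is the part of this rounded polyhedron outside the open balls of radius $e^{-4/\varepsilon}$ about the vertices. For small $\varepsilon$ it is smooth and embedded. It has $K<0$ on the open strips, and its second fundamental form vanishes everywhere else.

### 5.2. A saddle at each vertex

Put a vertex at the origin. By Theorem C, $S(b_0)\prec\Lambda(u_0)$ for some $b_0>0$.

To obtain focal points later, we arrange that this expanding isotopy has $\mu<0$ somewhere. First move $S(b_0)$ for a short time with initial normal velocity $-\chi k$. Here $|\chi|\le1$, the function $\chi$ equals $1$ outside a very short arc, and $\chi=-1$ at some point where $k\ne0$. This motion is expanding. By Lemma 1(b), we can continue from its final curve to $\Lambda(u_0)$.

Using Lemma 1(a), attach the family $S$ at the beginning and the family $\Lambda$ at the end. After reparametrizing time, we obtain an expanding isotopy $\gamma^s$, $-9\le s\le-1$, and a constant $b>0$ such that
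$$\gamma^s=S(be^s)\ \ (s\le-6),\qquad \gamma^s=\Lambda(u_1e^{-s})\ \ (s\ge-4).$$
It has $\mu<0$ at some point with $-6<s<-4$. **We fix these isotopies, one for each vertex, before choosing $\varepsilon$.**

In cylindrical coordinates $(\rho,\theta,z)$, the *inner model* is a graph $z=H(\rho)\sin2\theta$ with
$$H=b\rho^{1+\varepsilon}\quad\text{for }\rho\ge e^{-10/\varepsilon}.$$
We extend $H$ inward by prescribing $\alpha=\rho H'/H$. Let $\alpha$ be smooth, take values in $[1+\varepsilon,2]$, equal $2$ for very small $\rho$, and satisfy $|\dot\alpha|<\varepsilon$, where $\dot\alpha=d\alpha/d\log\rho$.

Near the origin the graph is $z=\mathrm{const}\cdot xy$. Elsewhere its Hessian determinant is
$$-\frac{H^2}{\rho^4}\Big[\big(\alpha(\alpha-1)+\dot\alpha\big)(4-\alpha)\sin^22\theta+4(\alpha-1)^2\cos^22\theta\Big]<0.$$
So the inner model is smooth and has $K<0$.

Let $r$ be the distance from the vertex, and from now on put
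$$s=\varepsilon\log r .$$
Where $-9\le s\le-7$, the ratios $\rho/r$ and $H/\rho$ lie between positive constants, and the slope of the graph is bounded. The last formula then gives
$$K\le-c_0\varepsilon^2/r^2\qquad(-9\le s\le-7).\tag{10}$$
Here and below, $c_0,c_1,C,C_1$ are positive constants independent of $\varepsilon$.

### 5.3. Joining the models

Intersect either model with the sphere of radius $r=e^{s/\varepsilon}$, and rescale to $S^2$.

- For $s\in[-9,-6]$, the inner model gives the curve $z=be^s\rho^{1+\varepsilon}\sin2\theta$.
- For $s\in[-4,-1]$, the outer model gives the link rounded with $\eta=u_1e^{-s}x^{1-\varepsilon}$.

These equations depend smoothly on $(\varepsilon,s)$. At $\varepsilon=0$ they cut out $\gamma^s$ transversally. So the slices are normal graphs $\gamma^s[y^\varepsilon]$, with $y^\varepsilon\to0$ in $C^\infty$ as a function of both variables.

Multiply $y^\varepsilon$ by a fixed cutoff function of $s$ that equals $1$ near $[-9,-7]\cup[-3,-1]$ and $0$ near $[-6,-4]$. This gives isotopies $\hat\gamma$ on $[-9,-1]$ that converge to $\gamma$ in $C^\infty$ as $\varepsilon\to0$. Define the *neck* at the vertex by
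$$X(r,\theta)=r\,\hat\gamma(\varepsilon\log r,\theta),\qquad -9\le s\le-1 .$$
It is an embedded annulus, because it meets each sphere in an embedded curve.

Let $\Sigma_\varepsilon$ consist of the necks, the inner models in the regions $s\le-9$, and the outer model beyond the necks. For small $\varepsilon$, this is a smooth closed embedded surface. It is obtained from $\Pi$ by rounding thin strips and replacing a small disc at each vertex by another small disc. So there is a homeomorphism $\Pi\to\Sigma_\varepsilon$ whose displacement is as small as we wish when $u_0$ and $\varepsilon$ are small.

Call the region $-7\le s\le-3$ the *middle* of a neck. By construction:

$(*)$ *At each point outside the middles, either $K<0$ or the second fundamental form vanishes.*

### 5.4. Geometry of a neck

We have $X_r=\hat\gamma+\varepsilon\hat\gamma_s$ and $X_\theta=r\hat\gamma_\theta$. Let $N,k,v$ and $\ell=|\hat\gamma_\theta|$ refer to $\hat\gamma$. The unit normal is $\nu=N+O(\varepsilon)$, and
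$$X_{rr}\cdot\nu=\frac{\varepsilon v+O(\varepsilon^2)}r,\qquad X_{r\theta}\cdot\nu=O(\varepsilon),\qquad X_{\theta\theta}\cdot\nu=r\big(k\ell^2+O(\varepsilon)\big).$$
The first fundamental form has determinant $r^2\ell^2(1+O(\varepsilon))$. Hence, with $\mu$ referring to the fixed isotopy $\gamma$,
$$r^2K=-\varepsilon\mu(s,\theta)+o(\varepsilon)\quad\text{uniformly on the neck.}\tag{11}$$
Also $|\mathrm{II}|=O(1/r)$ and $X\cdot\nu=O(\varepsilon r)$. So for small $\varepsilon$, every unit speed geodesic in the neck satisfies
$$(r^2)''=2+2\,\mathrm{II}(X',X')\,(X\cdot\nu)\ge1.\tag{12}$$

## 6. Proof of Theorem B

Given a complete unit speed geodesic, call a time interval a *passage* if it is a maximal interval spent in one neck and the geodesic meets the middle of that neck during it. By (12), passages are compact. They are disjoint. They are also locally finite, since each middle is at positive distance from the boundary of its neck.

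**Lemma 4.** *If $\varepsilon$ is small enough, then on every passage $I$ the curvature $K$ is not identically zero, and*
$$\int_IKf^2\,dt\le\frac12\int_If'^2\,dt\qquad\text{for all }f\in H^1(I).\tag{13}$$

No boundary condition is imposed on $f$.

*Proof.* Let $r$ attain its minimum over $I$ at $t=0$, and let $s_*\le-3$ be the value of $s$ there. The assertion is invariant under dilation, so we rescale to have $r(0)=1$. Then $s=s_*+\varepsilon\log r$. By (12) and (11),
$$1+t^2/2\le r^2\le(1+|t|)^2,\qquad |K|\le\frac{C\varepsilon}{1+t^2}.\tag{14}$$

Write $f=f_0+\xi$ with $f_0=f(0)$, and let $\|\cdot\|$ be the $L^2(I)$ norm. Hardy's inequality $\int\xi^2/t^2\le4\|f'\|^2$ and the bound $|\xi|\le|t|^{1/2}\|f'\|$ give
$$\int_I|K|\xi^2\le4C\varepsilon\|f'\|^2,\qquad\int_I|K\xi|\le C_1\varepsilon\|f'\|.\tag{15}$$

*Case 1: $s_*\ge-8$.* We claim that there is $c_1>0$ such that $\int_IK\le-c_1\varepsilon$ for all such passages and all small $\varepsilon$.

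If not, there is a sequence of such passages with $\varepsilon\to0$ and $\liminf\varepsilon^{-1}\int_IK\ge0$. Passing to a subsequence, we may assume that they occur at one vertex and that $s_*\to s_\infty$.

Both endpoints of each passage lie on $s=-1$, where $r\ge e^{2/\varepsilon}$. So the intervals $I$ exhaust $\mathbb R$, and $r'(0)=0$. The rescaled necks converge smoothly, on compact subsets of $\{r>0\}$, to the cone over $\gamma^{s_\infty}$. The metric of this cone is $dr^2+r^2d\sigma^2$. Along a further subsequence, the geodesics therefore converge locally uniformly to a cone geodesic
$$r^2=1+t^2,\qquad\sigma=\sigma_0\pm\arctan t .$$
By (11), (14) and dominated convergence,
$$\frac1\varepsilon\int_IK\,dt\longrightarrow-\int_{\mathbb R}\frac{\mu(s_\infty,\sigma(t))}{1+t^2}\,dt=-\int_{\sigma_0-\pi/2}^{\sigma_0+\pi/2}\mu(s_\infty,\sigma)\,d\sigma .$$
This is negative because $\gamma$ is expanding, a contradiction. The claim follows.

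Combining the claim with (15), we get
$$\int_IKf^2\le-c_1\varepsilon f_0^2+2C_1\varepsilon|f_0|\,\|f'\|+4C\varepsilon\|f'\|^2\le\Big(\frac{C_1^2}{c_1}+4C\Big)\varepsilon\|f'\|^2 .$$
This gives (13) for small $\varepsilon$.

*Case 2: $s_*<-8$.* By (14), we have $s\le-7$ for all $t\in I$ with $|t|\le e^{1/\varepsilon}-1$. At these times (10) applies. Since the passage reaches the middle, $I$ contains $[0,1]$ or $[-1,0]$. So the negative and positive parts of $K$ satisfy
$$\int_IK^-\ge\frac{c_0\varepsilon^2}4,\qquad\int_IK^+\le\frac{2C\varepsilon}{e^{1/\varepsilon}-1}.$$
From $f_0^2/2-\xi^2\le f^2\le2f_0^2+2\xi^2$ we obtain
$$\int_IKf^2\le f_0^2\int_I\big(2K^+-\tfrac12K^-\big)+2\int_I|K|\xi^2 .$$
For small $\varepsilon$, the first term is nonpositive, and the second is at most $8C\varepsilon\|f'\|^2$. This gives (13).

In both cases $K$ is negative somewhere on $I$. ∎

**The Anosov property.** Take $\varepsilon$ small enough for Lemma 4. By $(*)$, we have $K\le0$ outside the passages. So along any geodesic,
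$$\int_{t_1}^{t_2}\big(f'^2-Kf^2\big)\ge\frac12\int_{t_1}^{t_2}f'^2\tag{16}$$
whenever neither $t_1$ nor $t_2$ is interior to a passage.

Suppose that a solution of $J''+KJ=0$ vanishes at two times. Let $f$ equal $J$ between these times and $0$ elsewhere. On a large interval the left side of (16) is zero, so $J\equiv0$. Thus there are no conjugate points.

Next, suppose that $J$ is a nonzero solution bounded on $\mathbb R$. Then $J''$ is bounded, and hence so is $J'$. For $f=J$, the left side of (16) equals $[JJ']_{t_1}^{t_2}$, so $J'\in L^2(\mathbb R)$. As $J''$ is bounded, $J'\to0$ at $\pm\infty$. Applying (16) again gives $J'\equiv0$.

It follows that $K\equiv0$ along the geodesic. By Lemma 4, the geodesic has no passages. By $(*)$, the second fundamental form vanishes along it, so it is a complete straight line in $\mathbb R^3$. This is impossible on a compact surface. By Eberlein's theorem, $\Sigma_\varepsilon$ is Anosov.

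**Focal points.** Fix $(s,\theta)$ with $-6<s<-4$ and $\mu(s,\theta)<0$. Start a geodesic at the corresponding point of the neck in the direction $X_r$, and rescale so that $r(0)=1$. By (12) and $|r'|\le1$, for small $\varepsilon$ it stays in the neck and satisfies (14) for $0\le t\le\varepsilon^{-2}$. As $\varepsilon\to0$, it converges to the ray $r=1+t$ of the limiting cone.

For $f=1-\varepsilon^2t$, dominated convergence gives
$$\int_0^{\varepsilon^{-2}}\big(f'^2-Kf^2\big)=\varepsilon^2+\varepsilon\mu(s,\theta)+o(\varepsilon)<0 .$$
Let $J$ be the Jacobi field with $J(0)=1$ and $J'(0)=0$. If $J$ had no zero on this interval, the integral would equal $\int J^2\big((f/J)'\big)^2\ge0$. So $J$ has a zero as well as a critical point, which means that $\Sigma_\varepsilon$ has focal points. The zero is simple, so it persists under $C^2$-small changes of the metric.

**Analyticity.** Approximate a defining function of $\Sigma_\varepsilon$ by a polynomial, in the $C^3$ norm on a closed tubular neighbourhood. The zero set of the polynomial in that neighbourhood is a real-analytic surface $\Sigma$ that is $C^3$-close to $\Sigma_\varepsilon$. Its metric is $C^2$-close to that of $\Sigma_\varepsilon$, so it is Anosov and has focal points. This proves Theorem B. ∎

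## 7. The polyhedra, and the proof of Theorem A

Polyhedra with negative curvature at every vertex are not new; see [BMS, HKK]. For completeness, we construct embedded ones in every genus $g\ge2$. We start from a flat torus of the kind found by Brehm [Br].

**A flat torus.** Identify $\mathbb R^3$ with $\mathbb C\times\mathbb R$. Let $\omega=\pi/6$ and $h>0$, and put
$$P_j=(e^{ij\omega},0),\qquad Q_j=(e^{ij\omega},h)\qquad(j\in\mathbb Z/12).$$
For each $m\in\{0,2\}$, form the band consisting of the triangles $P_jP_{j+1}Q_{j+m+1}$ and $P_jQ_{j+m}Q_{j+m+1}$.

The band $m=0$ is the lateral surface of a prism. At height $th$, with $0<t<1$, the band $m=2$ is the polygon $A_0B_0A_1B_1\ldots$, where
$$A_j=e^{ij\omega}(1-t+te^{2i\omega}),\qquad B_j=e^{ij\omega}(1-t+te^{3i\omega}).$$
This polygon lies strictly inside the prism. The arguments of $A_0,B_0,A_1$ lie in $(0,\pi/2)$, and
$$\begin{aligned}
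\operatorname{Im}(\bar A_0B_0)&=t^2\sin\omega+t(1-t)(\sin3\omega-\sin2\omega)>0,\\
\operatorname{Im}(\bar B_0A_1)&=(1-t)^2\sin\omega+t(1-t)(\sin3\omega-\sin2\omega)>0 .
\end{aligned}$$
So the polygon winds once, monotonically, around $0$, and is simple. The two bands therefore form an embedded torus.

The rotation by $\omega$ and the half-turn $(\zeta,z)\mapsto(\bar\zeta,h-z)$ preserve this torus. They generate a group acting transitively on its $24$ vertices. As there are $48$ triangles, every angle sum is $2\pi$.

**A deformation.** Put $z_j=j(12-j)$ for $0\le j\le12$. Raise $P_j$ by $\tau z_j$ and lower $Q_j$ by $\tau z_j$. We compute the derivative at $\tau=0$ of the angle sum at $P_j$, in the limit $h\to\infty$.

The unit vectors from $P_j$ to the points $Q_i$ tend to the vertical, and their $\tau$-derivatives tend to zero. In each band, the angle between two such vectors therefore has derivative tending to zero. The other two angles have derivatives tending to $(z_j-z_{j\pm1})/|P_1-P_0|$. So the total derivative tends to
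$$\frac{2(2z_j-z_{j-1}-z_{j+1})}{|P_1-P_0|}=\frac4{|P_1-P_0|}>0\qquad(j\ne0).$$
By symmetry, the same holds at $Q_j$. Fix a large $h$. Then, for all small $\tau>0$, every angle sum exceeds $2\pi$ except possibly those at $P_0$ and $Q_0$.

**Tunnels.** Start at an interior point of a face of an embedded polyhedron, and follow a generic ray into the enclosed solid. It first meets the surface again transversally, at an interior point of another face. Drill out a thin triangular prism along this segment.

This raises the genus by one and leaves the old angle sums unchanged. Each of the six new vertices has angle sum $2\pi-\alpha_1+\alpha_2+\alpha_3$, where the $\alpha_i$ are the face angles of a nondegenerate trihedral angle. By the strict spherical triangle inequality, this exceeds $2\pi$.

**Genus two.** In the undeformed torus, drill a tunnel starting from the face $\Delta=P_0Q_0Q_1$. Choose its opening to be a small positively homothetic copy of $\Delta$, so that the rest of $\Delta$ consists of three trapezoids.

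Slide the opening slightly along the direction of the tunnel. The trapezoids tilt out of the plane of $\Delta$. By the strict triangle inequality, the angle sums at $P_0$ and $Q_0$ become greater than $2\pi$. Those at the six new vertices remain greater than $2\pi$.

Triangulate this surface without adding vertices. Now apply the deformation above to the $24$ old vertices, with $\tau>0$ very small, keeping the six new vertices fixed. The surface remains embedded. By continuity, the angle sums at $P_0$, $Q_0$ and the new vertices still exceed $2\pi$.

At any other vertex, the triangle inequality shows that the angle sum is at least the corresponding angle sum of the deformed torus. So it too exceeds $2\pi$.

We have obtained an embedded polyhedron of genus $2$ with all angle sums greater than $2\pi$. Drilling $g-2$ further tunnels gives one of genus $g$, for any $g\ge2$. Theorem B now implies Theorem A. ∎

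## References

[An] S. Angenent, *The zero set of a solution of a parabolic equation*, J. Reine Angew. Math. 390 (1988), 79–96.

[BMS] A. Barros, E. Medeiros, R. Silva, *Two counterexamples of global differential geometry for polyhedra*, JP J. Geom. Topol. (2011).

[Br] U. Brehm, Oberwolfach report, 1978.

[BLZ] P. Bryan, M. Langford, J. J. Zhu, *Sharp distance comparison for curve shortening flow on the round sphere*, Ann. Sc. Norm. Super. Pisa Cl. Sci.; arXiv:2310.02649.

[DP1] V. Donnay, C. Pugh, *Anosov geodesic flows for embedded surfaces*, Astérisque 287 (2003), 61–69.

[DP2] V. Donnay, C. Pugh, *Finite horizon Riemann structures and ergodicity*, Ergodic Theory Dynam. Systems 24 (2004), 89–106.

[DV1] V. Donnay, D. Visscher, *A new proof of the existence of embedded surfaces with Anosov geodesic flow*, Regul. Chaotic Dyn. 23 (2018), 685–694.

[DV2] V. Donnay, D. Visscher, *Construction and upper bound on the minimum genus of an embedded surface with Anosov geodesic flow*, arXiv:2607.08439 (2026).

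[E] P. Eberlein, *When is a geodesic flow of Anosov type? I*, J. Differential Geom. 8 (1973), 437–463.

[Ga] M. Gage, *Curve shortening on surfaces*, Ann. Sci. École Norm. Sup. 23 (1990), 229–256.

[Gr] M. Grayson, *Shortening embedded curves*, Ann. of Math. 129 (1989), 71–111.

[HKK] S. Hisakawa, S. Kaji, R. Kawai, *Polyhedra of constant Gaussian curvature*, arXiv:2512.19106 (2025).

[Ho] E. Hopf, *Closed surfaces without conjugate points*, Proc. Natl. Acad. Sci. USA 34 (1948), 47–51.

[Kl] W. Klingenberg, *Riemannian manifolds with geodesic flow of Anosov type*, Ann. of Math. 99 (1974), 1–13.

[Ko] M. Kourganoff, *Embedded surfaces with Anosov geodesic flows, approximating spherical billiards*, arXiv:1612.05430 (2016).

[N] J. Nash, *$C^1$ isometric imbeddings*, Ann. of Math. 60 (1954), 383–396.
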